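\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\M{\mathbb M}
\def\E{\mathbb E}
\def\Pr{\mathbb P}
\def\Ez{\mathsf E}
\def\bV{\mathbf V}
\def\bB{\mathbf B}
\def\bz{\mathbf z}
\def\L{\Lambda}
\def\ve{\varepsilon}
\def\vt{\vartheta}
\def\tU{\widetilde U}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

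\begin{document}

\title{Deconfinement in four-dimensional lattice Yang-Mills theory
at exponentially low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Wilson's lattice gauge theory in $3+1$ dimensions, with any compact matrix
group, is shown to be deconfined when the inverse coupling $\beta$ and the
(even) number $n$ of time slices satisfy $\beta\ge C\log n$. Polyakov loops
have long range order, and center symmetry, when present, is spontaneously
broken. The theorem of Borgs and Seiler requires $\beta\ge Cn$. The logarithm
is the order predicted by asymptotic freedom. The proof uses a gauge covariant
smoothing of finite range, modeled on the three-dimensional Yang-Mills heat
flow. The smoothed curvature is shown to obey the Gaussian upper bounds of a
free field at all scales up to $e^{c\beta}$, in infinite volume. The main
tools are a Gaussian domination inequality for nonlinear observables and a
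stability estimate for the smoothing under a Carleson condition on the
curvature.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The deconfinement temperature}

A gauge field in thermal equilibrium is described by Wilson's measure on the
lattice $\Z^3\times\Z_n$. The period $n$ is the inverse temperature in lattice
units. The only other parameter is the inverse coupling $\beta$. Polyakov
\cite{Po} and Susskind \cite{Su} argued that static quarks are liberated at
high temperature. In mathematical terms, the trace of the holonomy around the
time circle should have long range order as a function of the spatial position
of the circle. This was proven by Borgs and Seiler \cite{BS} for $U(N)$ and
$SU(N)$, under a condition of the form $n\le c\beta$. Tomboulis and Yaffe
\cite{TY} also proved high temperature deconfinement for $SU(2)$.

A linear condition does not reach physical temperatures. As the lattice spacing
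$a$ goes to zero, $\beta$ is expected to grow like $\log(1/a)$; see
\cite[Section 3]{Ch}. The condition $n\le c\beta$ then covers only temperatures
$1/(na)$ which diverge almost as fast as the cutoff. Asymptotic freedom
predicts that deconfinement persists up to $n=e^{c\beta}$. We are going to
prove this, with a small constant $c$, for every compact matrix group.

\subsection{Smoothing and local observables}

The obstacle can be seen already in the free field. The integral of the
potential along a line of length $n$ has variance of order $n/\beta$, so the
holonomy is completely disordered once $n\gg\beta$. But if the line is first
averaged over transverse distances comparable to $n$, the variance is of order
$1/\beta$, whatever $n$ may be. One should therefore look for order in a
smoothed holonomy. For a non-abelian group the smoothing has to be nonlinear,
since it must respect gauge transformations.

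Charalambous and Gross \cite{CG} proposed the three-dimensional Yang-Mills heat
flow for the regularization of holonomies. They solved the heat equation on
bounded regions, so that the regularized holonomies would be local observables.
Related proposals in the physics literature are \cite{NN,Lu}. The flow has
since been used to build state spaces for the three-dimensional Euclidean
theory \cite{CC,CCHS}. Locality is essential in the present paper, because
reflection positivity applies only to observables lying on one side of a
mirror. We obtain it by replacing the flow with a sequence of averaging steps
of finite range. As in \cite{CG}, the smoothing acts on three-dimensional
slices of the four-dimensional field.

The analytic difficulty also has a counterpart in \cite{CG}. The uniqueness
proof in Section 9 of that paper controls the $L^2$ distance between two flows
$A_1,A_2$, with curvatures $B_1,B_2$, by estimating the term
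\begin{equation}\label{bad}
\big(B_1+B_2,\,[(A_1-A_2)\wedge(A_1-A_2)]\big)
\end{equation}
with the help of $\int\|B_j(t)\|_\infty dt<\infty$. For a slice of the
four-dimensional field, $B(t)$ has size $\beta^{-1/2}t^{-1}$. Over $c\beta$
dyadic scales its integral is of order $\beta^{1/2}$, which is far too large.
The sum of the \emph{squares} of the dyadic contributions is small, however.
We will remove the analog of \eqref{bad} by a change of unknown, leaving only
quadratic terms.

\subsection{Technical description and history}

Gaussian domination was introduced by Fr\"ohlich, Simon and Spencer
\cite{FSS} and is the basis of \cite{BS}. In its classical form it bounds
linear functions of the spins. Lemma \ref{lemstep} extends it to all Lipschitz
functions, at the price of a small independent noise on each link. The passage
from one lattice step to many is in the spirit of the estimates of Carne
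\cite{Ca} and of Lyons and Zheng \cite{LZ} for reversible Markov processes. It
shows that an observable living in a hyperplane varies slowly when the
hyperplane is moved in its normal direction. Reflection in diagonal planes,
familiar from \cite{MM}, converts this into slow variation within the
hyperplane. The usual torus is not reflection positive for diagonal planes, so
we carry out this step for pressures, which do not feel boundary conditions.
Compare the infinite volume chessboard estimates of Hadas and Peled \cite{HP}.

Slow variation does not exclude a large constant curvature. That is done by one
more reflection, using the fact that curvature is odd. The idea that positivity
forbids odd condensates goes back to Vafa and Witten \cite{VW}.

These arguments apply to the smoothed curvature at a given scale, provided that
it is a Lipschitz function of the field with the same constant as in the linear
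theory, up to a bounded factor. This in turn holds when the curvature at
smaller scales satisfies a Carleson condition. The two statements are combined
in an induction over scales. Carleson conditions are the natural smallness
hypothesis for critical parabolic problems \cite{KT}, and we exploit ours by a
Bellman function, as in \cite{NTV}.

Iterated gauge covariant averages were used numerically in \cite{APE,Te}, and
rigorously by Balaban \cite{Ba1}. Balaban's ultraviolet stability theorem
\cite{Ba2,Ba3} bounds effective densities on a finite torus, and allows the
effective coupling to grow much further than we do. We use none of its results,
and we construct no effective action. To our knowledge the linear condition of
\cite{BS} has not been improved to a logarithmic one before.

\section{Statement of results}

\begin{notation}{\rm
$G$ is a closed subgroup of $U(N)$. The space $\M$ of complex $N\times N$
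matrices carries the inner product $\<a,b\>=\mathrm{Re}\tr a^*b$ and its norm
$|a|$. The letters $C,c$ and the constants implicit in $O(\cdot)$ denote
positive numbers depending only on $N$.

We fix an even integer $n\ge8$ and work on $\Z^3\times\Z_n$. The coordinates
$x_0,x_1,x_2$ are spatial. The time coordinate $x_3\in\Z_n$ is pictured as
vertical. The unit vectors are $e_i$, and on lattice vectors $|\cdot|$ is the
maximum norm.

A connection assigns a matrix $U(b)\in G$ to each oriented link $b=(x,y)$, with
$U(y,x)=U(x,y)^{-1}$. Its holonomy $U(\gamma)$ along a path is the product of
these matrices, from left to right. A gauge transformation replaces $U(x,y)$ by
$g(x)U(x,y)g(y)^{-1}$. Wilson's measure on the torus $\Z_M^3\times\Z_n$ has
density proportional to
\[
\exp\Big(-\frac\beta2\sum_p|U(\partial p)-1|^2\Big)
\]
with respect to Haar measure, the sum being over unoriented plaquettes. A
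\emph{periodic state} is a weak limit of these measures along a subsequence of
$M=2^j\to\infty$. It is a Gibbs state, and by the Gibbs property the
convergence holds for all bounded measurable local functions. We write $\E$,
$\Pr$ and $\|\cdot\|_p$ for expectation, probability and $L^p$ norm in an
arbitrary periodic state.
}\end{notation}

\subsection{Long range order of Polyakov loops}

For $x\in\Z^3$ the Polyakov loop $P_x$ is the trace of the holonomy around the
time circle at $x$. Put $\mathcal C(x)=\E[P_0\overline{P_x}]$. If $G$ contains
a scalar matrix $\zeta\ne1$, then multiplying all vertical links between two
consecutive times by $\zeta$ preserves the action and multiplies $P_x$ by
$\zeta$. This is the \emph{center symmetry}.

\begin{theorem}\label{thmD} $($Deconfinement.$)$
There is a constant $C_0$, depending only on $N$, such that if
$\beta\ge C_0\log n$ then every periodic state satisfies
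\begin{equation}\label{LRO}
\inf_{R\ge0}\ \mathcal C(Re_1)>0 .
\end{equation}
If $G$ contains a scalar matrix other than $1$, as $SU(N)$ does for $N\ge2$,
then there is a Gibbs state which is not invariant under the center symmetry.
\end{theorem}

The proof is completed in Section \ref{secLRO}.

\begin{remark}{\rm (The range of temperatures.)
For $SU(N)$, one loop perturbation theory places the transition at
$\beta\sim(11N/12\pi^2)\log n$. So the logarithm is expected to be optimal,
although our constant is not. The theorem implies that a scaling limit which
confines at some positive temperature can only be taken with
$\beta=O(\log(1/a))$. We prove nothing about confinement for
$\beta<C_0\log n$, and we do not construct a continuum limit.
}\end{remark}

\subsection{A smoothing of finite range}

\begin{definition}\label{defsm}{\rm
Let $\xi(b)\in\M$ be independent centered Gaussian variables with covariance
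$\beta^{-1}I$, independent of $U$, one for each link, with
$\xi(y,x)=\xi(x,y)^*$. Put $\tU=U+\xi$. From now on $\E$ includes the average
over $\xi$. We restrict $\tU$ to the \emph{slice} $x_0=0$ and regard it as a
field on $\Z^3$, with coordinates $x_1,x_2,x_3$, periodic in $x_3$. Let
$V_0(b)=\pol\tU(b)$, where $\pol a=a(a^*a)^{-1/2}\in U(N)$.

Let $r_k=3^k$, and let $\phi_k$ be the uniform distribution on the cube
$\{z\in\Z^3:|z|<r_k/2\}$. Let $\gamma_z$ be the path from $0$ to $z$ which
moves parallel to $e_1$, then to $e_2$, then to $e_3$. For a connection $V$ and
a link $b=(x,y)$ put
\[
V^z(b)=V(x+\gamma_z)\,V(b+z)\,V(y+\gamma_z)^{-1}.
\]
Define $U(N)$ valued connections recursively by
\begin{equation}\label{step}
V_k(b)=\pol\big(\Ez_zV_{k-1}^z(b)\big),
\end{equation}
where $\Ez_z$ is the average with respect to $\phi_k$. (If the average is
singular, put $V_k(b)=V_{k-1}(b)$.) For $i<j$ let
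$B_k^{ij}(x)=V_k(\partial p)-1$, where $p$ is the plaquette based at $x$ and
spanned by $e_i,e_j$. Finally put
\[
\delta_k(x)=r_k^2\max\{|B_k^{ij}(y)|:\ |y-x|\le r_k,\ i<j\}.
\]
}\end{definition}

The map $V_0\mapsto V_k$ commutes with gauge transformations, with translations
and with the reflection of any one coordinate. The matrix $V_k(b)$ depends only
on links within distance $\frac34r_k$ of $b$. On slowly varying connections,
\eqref{step} is formally a step of the Yang-Mills heat flow of duration
$(r_k^2-1)/24$. Thus $\delta_k$ is the analog of $t|B(t)|$.

\begin{theorem}\label{thmA} $($Apriori estimate.$)$
Suppose that $r_k\le n$ and $\beta\ge C(k+1)$. Then
\[
\E\exp\big(c\beta\min(1,\delta_k(x))^2\big)\le2 .
\]
\end{theorem}

There is no upper bound on $n$ here, so the estimate is uniform down to zero
temperature. It will be proven in Section \ref{secAP}.

The infimum in \eqref{LRO} is expected to vanish in the continuum limit,
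because of the self-energy of the loop. The smoothed loop has order of size
one.

\begin{theorem}\label{thmO} $($A smoothed order parameter.$)$
Suppose that $\beta\ge C_0\log n$. Let $k$ be the largest integer with
$8r_k\le n$, and let $\Pi$ be the trace of the holonomy of $V_k$ around the
time circle at the origin. For $\rho=2^jr_k$ let $\mathcal M_\rho$ denote the
average over translations by the vectors of $r_k\Z^2\cap[0,\rho)^2$ in the
$(x_1,x_2)$ plane. Then $\|\mathcal M_\rho\Pi\|_2\ge3/4$ for all $j\ge0$.
\end{theorem}

\subsection{Gaussian domination for nonlinear observables}

If $\theta$ is an isometry of the lattice and $X$ is a function of the field,
then $\theta X$ denotes the function obtained by moving $X$ with $\theta$.
Lipschitz constants refer to the Euclidean norm $(\sum_b|\tU(b)|^2)^{1/2}$,
each link of $\Z^3\times\Z_n$ being counted once.

\begin{theorem}\label{thmG}
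Let $\rho\ge1$ be an integer. Let $X$ be a bounded, real, gauge invariant
function of the matrices $\tU(b)$ on the links of the slice with
$|x_1|,|x_2|\le\rho$, and let $L$ be its Lipschitz constant. If $\tau$ is the
translation by $se_1$ or $se_2$, with $|s|\le\rho$, then for every $\beta>0$
\begin{equation}\label{GD}
\E\,e^{X-\tau X}\le e^{C\rho L^2/\beta}.
\end{equation}
\end{theorem}

\begin{remark}{\rm (Four dimensions.)
In the linear theory the smoothed holonomy around a loop of size $r$ has
Lipschitz constant of order $r^{-1/2}$ on a three-dimensional slice. With
$\rho$ of order $r$, the right side of \eqref{GD} is then independent of $r$.
There is no room to lose a constant factor at each scale.
}\end{remark}

\section{Gaussian domination}\label{secGD}

In this section we prove Theorem \ref{thmG}.

\subsection{Reflections and pressures}

We will use the following standard facts \cite{OS,FILS,Ge}.

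\emph{Reflection positivity.} Let $\Theta$ be the reflection in a lattice
hyperplane $x_i=a$. On a torus it also fixes the opposite hyperplane, and the
two mirrors cut the torus in half. No plaquette crosses a mirror. Hence
\begin{equation}\label{RP}
\E[X\,\overline{\Theta X}]\ge0
\end{equation}
for bounded functions $X$ of $(U,\xi)$ in one closed half. This passes to
periodic states. Inequality \eqref{RP} also holds for the diagonal reflections
$\Theta_a(x_0,x_1)=(x_1+a,x_0-a)$ on the \emph{tilted torus}, whose spatial
periods are $(M,M,0)$, $(M,-M,0)$ and $(0,0,M)$. Indeed a plaquette crossing
one of the mirrors $x_0-x_1=a$, $a+M$ is cut along its diagonal. Its weight is
a constant times $\exp\beta\<h,\Theta_ah\>$, where $h$ is the holonomy along
two of its sides, and this is a positive definite kernel.

\emph{The chessboard estimate.} Suppose that a torus is divided into $m$ cells
by equally spaced parallel mirrors of this kind, or by three perpendicular
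families of them, with an even number of cells in each direction. If
$X_1,\dots,X_m\ge0$ are bounded and supported in the respective cells, then
$\E\prod_jX_j\le\prod_j(\E X_j^\sharp)^{1/m}$. Here $X^\sharp$ is the product
of the $m$ copies of $X$ obtained by repeated reflection.

\emph{The pressure.} For a bounded real local function $\varphi$ of $(U,\xi)$
and a sublattice $\Gamma\subset\Z^3$ of finite index, let
\[
p(\Gamma,\varphi)=\lim\frac1{\rm spatial\ volume}\log\E\exp\sum_{\gamma\in\Gamma}\gamma\varphi
\]
along growing finite volumes. The limit is the same for straight tori, tilted
tori and free boundary conditions, since these differ by surface terms. It is
convex in $\varphi$, and is unchanged if a spatial isometry is applied to both
$\Gamma$ and $\varphi$.

\emph{The transfer operator.} Fix a spatial direction on a torus. Let $u,u'$ be
the connections on two consecutive hyperplanes normal to it, regarded as points
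of a Euclidean space. If the links joining the hyperplanes are gauged to $1$,
the plaquettes between them have weight $e^{-\beta|u-u'|^2/2}$. Let $T$ be the
operator with kernel
\[
T(u,u')=e^{-S(u)/2}\,e^{-\beta|u-u'|^2/2}\,e^{-S(u')/2},
\]
where $S$ is the action within a hyperplane. It is positive semidefinite, and
commutes with the average $\mathsf P$ over gauge transformations.

\subsection{One lattice step}

\begin{lemma}\label{lemstep}
Let $\psi\neq0$ be a finite positive measure of compact support on a Euclidean
space, and let the law of $(u,u')$ be proportional to
$e^{-\beta|u-u'|^2/2}\psi(du)\psi(du')$. Let $\xi$ be an independent centered
Gaussian vector with covariance $\beta^{-1}I$. If $f$ has Lipschitz constant
$L$ and $f_\beta(u)=\E_\xi f(u+\xi)$, then
\[
\E\,e^{f_\beta(u)-f_\beta(u')}\le e^{L^2/\beta}.
\]
\end{lemma}

\begin{proof}
Put $m=u+u'+\xi$. In the expression $|u-u'|^2+|m-u-u'|^2$ the terms
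$\<u,u'\>$ cancel. Hence $u$ and $u'$ are independent and identically
distributed given $m$. Let $H(u)=f_\beta(u)-f(m-u)$. Then
\[
H(u)+H(u')=\big(f_\beta(u)-f(u+\xi)\big)+\big(f_\beta(u')-f(u'+\xi)\big).
\]
Given $(u,u')$, this is a centered $2L$-Lipschitz function of $\xi$. By the
Gaussian concentration inequality,
\[
\big(\E e^{H(u)}\big)^2\le\E\Big(\E[e^{H(u)}\mid m]^2\Big)
=\E e^{H(u)+H(u')}\le e^{2L^2/\beta}.
\]
Since $H(u)=f_\beta(u)-f(u'+\xi)$, Jensen's inequality in $\xi$ finishes the
proof.
\end{proof}

We will often pass from linear to quadratic bounds. If $Y$ is a random vector
in $\R^m$, then integration over a Gaussian $\lambda$ shows that
\begin{equation}\label{quad}
\E e^{\lambda\cdot Y}\le e^{a|\lambda|^2/\beta}\ \text{ for all }\lambda
\quad\text{implies}\quad \E e^{\beta|Y|^2/8a}\le2^{m/2}.
\end{equation}

\begin{corollary}\label{corplaq}
For any $m$ distinct plaquettes lying between two consecutive hyperplanes
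normal to a spatial direction,
$\E\exp(c\beta\sum_p|U(\partial p)-1|^2)\le C^m$.
\end{corollary}

\begin{proof}
On the torus, the law of the two hyperplanes has density proportional to
$T(u,u')(T^{M-1}\mathsf P)(u',u)$. Write
$T^{M-1}\mathsf P=T^h\mathsf P\,T\,\mathsf PT^h$ with $M=2h+2$. In the middle
factor use
$e^{-\beta|u-u'|^2/2}=\mathrm{const}\int e^{-\beta|u-m|^2}e^{-\beta|u'-m|^2}dm$.
This exhibits the law as a mixture of those in Lemma \ref{lemstep}. Apply that
lemma to linear functions $f$, and then \eqref{quad}. Each $|U(\partial p)-1|$
equals $|u(b)-u'(b)|$ for the corresponding link $b$.
\end{proof}

\subsection{Proof of Theorem \ref{thmG}}

By symmetry we may suppose that $\tau$ is the translation by $se_1$. Choose a
power of two $\ell$ with $40\rho\le\ell\le80\rho$, and put $\Gamma_0=\ell\Z^3$.
Let $\tau_0$ be the translation by $e_0$.

\medskip\noindent\emph{Step 1. Normal translations.} We claim that for
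$0<m<\ell$ and every sublattice $\Gamma\subset\Gamma_0$ of finite index,
\begin{equation}\label{p1}
p(\Gamma,X-\tau_0^mX)\le L^2/(\beta\ell^2).
\end{equation}
Use periodic boundary conditions in $x_1,x_2$, with period $M$, and free ones
in $x_0$. Gauge the links parallel to $e_0$ to $1$. Let $F$ be the sum of those
$\Gamma$-translates of $X$ which lie in a given hyperplane $x_0\in\ell\Z$.
Their supports are disjoint, so $F$ has squared Lipschitz constant at most
$\L^2:=(M/\ell)^2L^2$. By Gaussian concentration, integrating over the noise
replaces $F$ by $F_\beta$ at the cost of a factor $e^{\L^2/2\beta}$ for each
hyperplane that occurs. The stretch of length $\ell$ beginning at the given
hyperplane therefore contributes $e^{\L^2/\beta}$ times the operator
\[
T_F^{\,m}\,T^{\ell-m},\qquad T_F=e^{F_\beta}Te^{-F_\beta}.
\]
The kernel of $T_F$ is positive. So Lemma \ref{lemstep}, with
$\psi=|\chi|e^{-S/2}$ times Haar measure, gives
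\[
|(T_F\chi,\chi)|\le e^{\L^2/\beta}(T|\chi|,|\chi|)
\le e^{\L^2/\beta}\|T\|\,\|\chi\|^2 .
\]
Thus the numerical radius satisfies $w(T_F)\le e^{\L^2/\beta}\|T\|$. Berger's
inequality \cite{Pe} states that $w(A^m)\le w(A)^m$ for every bounded operator
$A$, and $\|A\|\le2w(A)$. Hence each stretch contributes at most
$2e^{(m+1)\L^2/\beta}\|T\|^\ell$ in norm. By the Perron-Frobenius theorem the
partition function grows like $\|T\|$ per unit length. Let the length, and then
$M$, tend to infinity to obtain \eqref{p1}.

\medskip\noindent\emph{Step 2. A diagonal reflection.} Put $a=5\rho$,
$m=10\rho$ and $X'=\Theta_a\tau_0^mX$. Both $X$ and $X'$ are supported in
$|x_0-x_1|\le\rho$, and so inside the strip $a-\ell<x_0-x_1<a$. Let
$\varphi=X-X'$. Apply the chessboard estimate on the tilted torus, with the
mirrors $x_0-x_1\in a+\ell\Z$, to $\exp\sum_{\Gamma_0}\gamma\varphi$. Repeated
reflection of the terms in any one strip produces a translate of
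$\sum_{\Gamma_1}\gamma(\varphi+\Theta_a\varphi)$, where
$\Gamma_1=\{\gamma\in\Gamma_0:\gamma_0+\gamma_1\in2\ell\Z\}$. Now
\[
\varphi+\Theta_a\varphi=Y+\Theta_aY,\qquad Y=X-\tau_0^mX .
\]
By convexity, symmetry and \eqref{p1},
\[
p(\Gamma_0,X-X')\le p(\Gamma_1,Y+\Theta_aY)\le p(\Gamma_1,2Y)\le4L^2/(\beta\ell^2).
\]
One checks that $\Theta_a\tau_0^m=\Theta_{a-s}\tau_0^{m-s}\tau$. So the same
argument, with $a-s$, $m-s$ and $-\tau X$ in place of $a$, $m$ and $X$, bounds
$p(\Gamma_0,X'-\tau X)$. Using convexity again,
\begin{equation}\label{p2}
p(\Gamma_0,X-\tau X)\le16L^2/(\beta\ell^2).
\end{equation}

\medskip\noindent\emph{Step 3. Return to the periodic state.} Divide the
straight torus into cubes of side $\ell/2$, times $\Z_n$, one of which contains
the support of $X-\tau X$. The reflected copies of this function form eight
$\Gamma_0$-periodic arrays. The chessboard estimate and convexity give, in the
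limit,
\[
\log\E e^{X-\tau X}\le(\ell/2)^3\,p\big(\Gamma_0,8(X-\tau X)\big).
\]
Apply \eqref{p2} to $8X$ to arrive at \eqref{GD}.\ \rule{0.5em}{0.5em}

\section{The smoothed connections}\label{secSM}

This section and the next are deterministic. We write $\L(x,\rho)$ for the cube
$\{y\in\Z^3:|y-x|\le\rho\}$, and $(\lambda*f)(x)=\sum_w\lambda(w)f(x+w)$.

\subsection{Curvature}

\begin{notation}\label{notgood}{\rm (Good gauges.)
For $k\ge1$ let $\ve_k(x)$ be $r_k^2$ times the maximum of $|B_{k-1}|$ and
$|B_{k-2}|$ over $\L(x,10r_k)$. Terms of negative level are omitted. Covering
this cube by smaller ones, we have
\begin{equation}\label{cover}
\ve_k(x)^2\le C\sum_u\big(\delta_{k-1}(x+u)^2+\delta_{k-2}(x+u)^2\big),
\end{equation}
where $u$ runs over at most $C$ vectors with $|u|\le10r_k$.

Suppose that $\ve=\ve_k(x)$ is small, and write $r=r_k$. In an axial gauge on
$\L(x,10r)$ the links of $V_{k-2}$ (of $V_0$, if $k=1$) are $1+O(\ve/r)$. Now
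$V^z(b)V(b)^{-1}$ is the holonomy around a strip of at most $2r$ plaquettes.
Hence in the same gauge the links of $V_{k-2}^z$, $V_{k-1}$, $V_{k-1}^z$ and
$V_k$ are all $1+O(\ve/r)$ on $\L(x,8r)$. We call this a \emph{good gauge at
$x$}. For any of these connections, and any path of length $|\gamma|=O(r)$ in
this cube,
\begin{equation}\label{lin}
V(\gamma)=1+\sum_{b\in\gamma}(V(b)-1)+O(|\gamma|^2\ve^2/r^2).
\end{equation}
In particular $V(\gamma)=1+O(\ve)$.
}\end{notation}

\begin{lemma}\label{lemcurv}
In a good gauge at $x$, for $j\in\{k-1,k\}$ with $j\ge1$, we have on
$\L(x,5r)$
\begin{align}
V_j(b)&=\Ez_zV_{j-1}^z(b)+O(\ve^2/r^2),\label{Vavg}\\
B_j&=\phi_j*B_{j-1}+O(\ve^2/r^2).\label{Bavg}
\end{align}
\end{lemma}

\begin{proof}
If $h$ is a random unitary matrix with mean $\bar h$, then
$1-\bar h^*\bar h=\Ez(h-\bar h)^*(h-\bar h)$. This gives \eqref{Vavg}. Applying
\eqref{lin} to a plaquette, we find
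$V_j(\partial p)=\Ez_zV^z_{j-1}(\partial p)+O(\ve^2/r^2)$. But
$V^z_{j-1}(\partial p)-1$ is the conjugate of $V_{j-1}(\partial p+z)-1$ by a
matrix $1+O(\ve)$. This gives \eqref{Bavg}.
\end{proof}

We will measure the curvature by means of finitely many loops. Let
$\vt=3^{-k_0}$ be a small constant, to be fixed in Section \ref{secAP}, and for
$k\ge k_0$ put $s=s_k=\vt r_k$. For $i<j$ let $H$ be the holonomy of $V_k$
around the rectangle
\[
x\to x+se_i\to x+se_i+se_j\to x-se_i+se_j\to x-se_i\to x,
\]
and put
\[
v_k^{ij}(x)=(H-H^*)/2,\qquad \zeta_k(x)=\max_{i<j}|v_k^{ij}(x)|.
\]
The reflection of $x_i$ about $x$ reverses the rectangle. Therefore any
reflection $\Theta$ of the coordinate $x_i$ satisfies
\begin{equation}\label{odd}
\Theta\big(v_k^{ij}(x)\big)=-v_k^{ij}(\Theta x).
\end{equation}
Note that $i$ is $1$ or $2$, a spatial direction.

\begin{lemma}\label{lemnet}
If $k\ge k_0$ and $\ve=\ve_k(x)$ is small then, with $C$ independent of $\vt$,
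\[
\delta_k(x)\le\vt^{-2}\max\{\zeta_k(y):y\in s_k\Z^3,\ |y-x|\le2r_k\}+C(\vt+\ve)\ve .
\]
\end{lemma}

\begin{proof}
Use a good gauge at $x$. A translation by at most $2s$ changes $\phi_k$ by
$O(\vt)$ in $\ell^1$. So by \eqref{Bavg} it changes $r^2B_k$ by
$O(\vt\ve+\ve^2)$. The holonomy $H$ at $y$ is a product of $2s^2$ plaquette
holonomies, each conjugated by a matrix $1+O(\ve)$. Also
$H-1=v_k^{ij}(y)+O(|H-1|^2)$. Hence, for $|y'-y|\le s$,
\[
v_k^{ij}(y)=2\vt^2\big(r^2B_k^{ij}(y')+O(\vt\ve+\ve^2)\big).
\]
Every $y'\in\L(x,r)$ is within distance $s$ of one of the points $y$.
\end{proof}

\subsection{Regular fields}

Let $\eta>0$ be a small constant, and let $K\ge1$ be an integer. In the end $K$
will be a small multiple of $\beta$. No constant will depend on $K$, and all
levels $k$ will be at most $K$.

\begin{definition}\label{defreg}{\rm
A \emph{row} of level $j$ and length $m$ is a set
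$\{x+lr_je_3:0\le l<m\}\subset\Z^3$. A field $\tU$ is \emph{$k$-regular} on a
cube if $\dist(\tU(b),U(N))\le1/2$ for the links of the cube, and every row
$\mathcal R$ in the cube, of level $0\le j\le k$ and any length $m$, satisfies
\begin{equation}\label{reg}
\sum_{x\in\mathcal R}\delta_j(x)^2\le\eta\,(1+m/K).
\end{equation}
For $k=-1$ only the first condition is imposed.
}\end{definition}

Suppose that $\tU$ is $(k-1)$-regular on $\L(x,100r_k)$, that
$|y-x|\le50r_k$, and that $1\le i\le j\le k$. A vertical segment of $r_j$ points
is a union of rows of level $i-1$, and also of rows of level $i-2$ if $i\ge2$.
So \eqref{cover} and \eqref{reg} give
\begin{equation}\label{carl}
\ve_i(y)^2\le C\eta,\qquad
\frac1{r_j}\sum_{|t|<r_j/2}\ve_i(y+te_3)^2\le C\eta\Big(\frac{r_i}{r_j}+\frac1K\Big).
\end{equation}
The last expression has sum at most $C\eta$ over $i\le j$. This is our Carleson
condition.

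\subsection{Transport across a mirror}

A smoothed link near a mirror depends on both sides of it. Nevertheless the
smoothed holonomy along a segment crossing the mirror nearly factors into a
function of one side and its reflection.

Let $\Theta$ be the reflection in $x_i=0$, where $i\in\{1,2,3\}$, and call $x_i$
the height. Let $y$ be a point of the mirror. A \emph{route} is a sequence
$\bz=(z_1,\dots,z_k)$ of independent vectors, $z_j$ having law $\phi_j$. Let
$z'$ denote the projection of $z$ to the mirror, and put $Y_k=y$ and
$Y_{j-1}=Y_j+z_j'$.

\begin{lemma}\label{lemmirror}
Let $t\ge2r_k$, and let $h$ be the holonomy of $V_k$ along the segment from
$y+te_i$ to $y-te_i$. For each route there is a unitary matrix valued function
$\sigma_\bz$ of $V_0$ with the following properties.

{\rm a)} It depends only on links at heights in $[0,t+r_k]$. Moreover
$\sigma_\bz=\sigma'_\bz V_0(Y_0+e_i,Y_0)$, where $\sigma'_\bz$ depends only on
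links at heights at least $1$.

{\rm b)} For every field,
\begin{equation}\label{mirror}
\Ez_\bz\big|h-\sigma_\bz(\Theta\sigma_\bz)^{-1}\big|^2
\le C\sum_{j=1}^k\Ez_\bz\min(1,\ve_j(Y_j))^2 .
\end{equation}

{\rm c)} If $i\ne3$ and the field is $(k-1)$-regular on $\L(y,100r_k)$, then
the right side of \eqref{mirror} is at most $C\eta$.
\end{lemma}

\begin{proof}
For $Y$ in the mirror let $h_j(Y)$ be the holonomy of $V_j$ from $Y+2r_je_i$ to
$Y-2r_je_i$. Let $\pi_z$ be the path which starts at $Y+2r_je_i$, follows
$\gamma_z$, and then descends straight to $Y+z'+2r_{j-1}e_i$. Let $\pi_z^+$ be
its continuation down to $Y+z'$. Write $V=V_{j-1}$ and $\ve=\ve_j(Y)$, and
suppose first that $\ve$ is small. In a good gauge at $Y$, \eqref{lin} and
\eqref{Vavg} show that $h_j(Y)$ is, up to $O(\ve^2)$, the average of the
holonomies of $V^z$ along the same segment. That is,
\[
h_j(Y)=\Ez_z\,V(\pi^+_z)\,V(\Theta\pi^+_{\Theta z})^{-1}+O(\ve^2).
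\]
Both factors are $1+O(\ve)$, so their product equals their sum minus $1$, up to
$O(\ve^2)$. Since $\Theta z$ and $z$ have the same law, we may therefore replace
$\Theta z$ by $z$ in the second factor. Thus
\begin{equation}\label{mir1}
h_j(Y)=\Ez_z\,V(\pi_z)\,h_{j-1}(Y+z')\,V(\Theta\pi_z)^{-1}+O(\min(1,\ve)^2).
\end{equation}
If $\ve$ is not small this holds trivially, all the matrices being unitary.

Let $\sigma_\bz$ be the product of the holonomy of $V_k$ from $y+te_i$ to
$y+2r_ke_i$, the holonomies $V_{j-1}(\pi_{z_j})$ for $j=k,\dots,1$, and the
holonomy of $V_0$ from $Y_0+2e_i$ to $Y_0$. For $j\ge1$ the links of $V_j$ used
here have height at least $2r_j$, and their range is $\frac34r_j$. This gives
a). Iterating \eqref{mir1} bounds
$|h-\Ez_\bz\sigma_\bz(\Theta\sigma_\bz)^{-1}|$ by the right side of
\eqref{mirror}. For unitary $h$ and $u$ one has $\Ez|h-u|^2=2\<h,h-\Ez u\>$,
and b) follows. If $i\ne3$ and $j<k$, then the law of $Y_j$ is a mixture of
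uniform laws on vertical segments of $r_k$ points. So c) follows from
\eqref{carl}.
\end{proof}

\section{Stability of the smoothing}\label{secST}

Let $\tU,\tU'$ be two fields, with smoothed connections $V_j,V_j'$. For a path
$\gamma$ define an orthogonal operator on $\M$ by
$\bV_j(\gamma)g=V_j(\gamma)\,g\,V_j'(\gamma)^{-1}$. Let $\bB_j$ denote
$\bV_j(\partial p)-1$. We compare the two connections by means of the $\M$
valued functions
\[
g_0=1,\qquad g_j(x)=\Ez_z\,\bV_{j-1}(x+\gamma_z)\,g_{j-1}(x+z).
\]
These play the role of gauge transformations, but are not required to be
unitary. Their covariant gradients $\alpha_j(x)\in\M^3$ have components
\[
\alpha_{j,i}(x)=\bV_j(x,x+e_i)\,g_j(x+e_i)-g_j(x).
\]

\begin{theorem}\label{thmS}
If $\eta$ is small enough then the following holds. Suppose that $\tU$ and
$\tU'$ are $(k-1)$-regular on $\L(x,100r_k)$, and let $d$ be the $\ell^2$ norm
of $\tU-\tU'$ over this cube. Then
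\[
|\alpha_k(x)|\le Cr_k^{-3/2}d,\qquad \dist(g_k(x),U(N))\le Cr_k^{-1/2}d .
\]
\end{theorem}

\begin{corollary}\label{corLip}
Suppose that $r_k\le n$. Let $\gamma_1,\dots,\gamma_q$ be paths starting at
$x$, of length at most $Dr_k$, which are closed on $\Z^2\times\Z_n$. Let $\Phi$
be a real Lipschitz function on $U(N)^q$, invariant under simultaneous
conjugation, and put $X=\Phi(V_k(\gamma_1),\dots,V_k(\gamma_q))$. Then there is
a bounded gauge invariant function $X^*$ of the links in $\L(x,(D+101)r_k)$,
with Lipschitz constant at most $C_{D,\Phi}\,r_k^{-1/2}$, such that $X^*=X$
whenever the field is $(k-1)$-regular on $\L(x,(D+100)r_k)$.
\end{corollary}

The proofs depend on three lemmas concerning a single step.

\subsection{One smoothing step}

Fix $j\ge1$. Write $r=r_j$, $\bV=\bV_{j-1}$, $g=g_{j-1}$ and
$\alpha=\alpha_{j-1}$. In this section $\ve=\ve_j(x)$ denotes the larger of the
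values for the two fields, and is assumed small. The two connections may be
gauge transformed independently, with $g$ transforming on the left and on the
right respectively. So we may use good gauges for both at once. Put
\begin{gather*}
g^w(x)=\bV(x+\gamma_w)g(x+w),\qquad \alpha^w(x)=\bV(x+\gamma_w)\alpha(x+w),\\
a(x)=\Ez_z\alpha^z(x),\qquad \mathsf v(x)=\Ez_z|\alpha^z(x)-a(x)|^2 .
\end{gather*}
We also need the oscillation of $\alpha$ along the paths. Define
\[
\nu(w)=\phi_j(w)+\frac1r\sum_{i=1}^3\phi_j\{z:w\in\gamma_z\cup(e_i+\gamma_z)\},
\qquad \omega(x)=\sum_w\nu(w)|\alpha^w(x)-a(x)| .
\]
The measure $\nu$ has mass at most $C$ and is supported in $|w|\le r$.

\begin{lemma}\label{lemone}
There is a real tensor valued kernel $\kappa_j$, independent of the fields,
supported in $|w|\le r$ and with $\sum_w|\kappa_j(w)|\le Cr^2$, such that in
good gauges at $x$
\begin{equation}\label{one}
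\alpha_j(x)=a+(\kappa_j*\bB_{j-1})\,a+O(\ve\omega+\ve^2|a|).
\end{equation}
Here $\kappa_j*\bB_{j-1}$ is a $3\times3$ matrix of operators on $\M$, and the
right side is evaluated at $x$.
\end{lemma}

\begin{proof}
Let $b=(x,y)$ with $y=x+e_i$. Write $\bV^z$ for the operator associated with
the pair $V^z_{j-1}(b),V'^z_{j-1}(b)$. Then $\alpha_i^z(x)=\bV^zg^z(y)-g^z(x)$,
and therefore
\begin{equation}\label{split}
\alpha_{j,i}(x)-a_i=\Ez_z\big[(\bV_j(b)-\bV^z)(g^z(y)-g(y))\big]
+\big(\bV_j(b)-\Ez_z\bV^z\big)g(y).
\end{equation}
For any path, the transported value of $g$ at the end, minus its value at the
beginning, is a sum of transported components of $\pm\alpha$, one for each
link. In good gauges the term from a link parallel to $e_l$ and based at $x+w$
is $\pm a_l+O(|\alpha^w-a|+\ve|a|)$. Applying this to $y+\gamma_z$ gives
\begin{equation}\label{path}
\Ez_z\Big|g^z(y)-g(y)-\sum_lz_la_l\Big|\le Cr(\omega+\ve|a|).
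\end{equation}
Since $\bV_j(b)-\bV^z=O(\ve/r)$ and $\Ez z=0$, the first term of \eqref{split}
equals
\[
-\sum_l\Ez_z\big[z_l(\bV^z-\bV(b))\big]a_l+O(\ve\omega+\ve^2|a|).
\]
Up to $O(\ve^2/r)$, the difference $\bV^z-\bV(b)$ is the signed sum of
$\bB_{j-1}$ over the strip swept out by $b$ along $\gamma_z$. This defines
$\kappa_j$ and gives the main term of \eqref{one}.

It remains to bound the second term of \eqref{split}. It must be bounded in
terms of $\alpha$, not of $g$. Let $h_z=V_{j-1}(b)^{-1}V^z_{j-1}(b)$, let
$\bar h=\Ez h_z$ and $\tilde h=\pol\bar h$, and use primes for the second field.
Write $g=g(y)$. For a pair of matrices $u,u'$ put $\partial u=ug-gu'$. The norm
of the second term is
\[
|\tilde hg\tilde h'^{-1}-\Ez\,h_zgh_z'^{-1}|
=|(\partial\tilde h)\tilde h'^{-1}-\Ez(\partial h_z)h_z'^{-1}| .
\]
Now $h_z$ is the holonomy around a closed path, along which the terms $\pm a_l$
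cancel. So the argument for \eqref{path} gives
\[
\theta:=\Ez|\partial h_z|\le Cr(\omega+\ve|a|).
\]
We have $\partial(uv)=u\,\partial v+(\partial u)v'$, and
$|\partial(h_z^*)|=|\partial h_z|$ by unitarity. Also
$\tilde h=\bar h(1-q)^{-1/2}$, where $q=\Ez(h_z-\bar h)^*(h_z-\bar h)$. Since
$h_z$ and $h_z'$ are $1+O(\ve/r)$, it follows that
$|\partial q|\le C\ve\theta/r$. The power series for $(1-q)^{-1/2}$ then gives
$\partial\tilde h=\Ez\,\partial h_z+O(\ve\theta/r)$. Hence the second term of
\eqref{split} is $O(\ve\theta/r)=O(\ve\omega+\ve^2|a|)$.
\end{proof}

The term $(\kappa_j*\bB_{j-1})a$ is the analog of \eqref{bad}. We remove it by
using the factorization $\phi_j=\psi_j*\phi_{j-1}$, where $\psi_j$ is uniform on
$r_{j-1}\{-1,0,1\}^3$. Define kernels by
\[
\lambda_0=0,\qquad\lambda_j=\psi_j*\lambda_{j-1}+\kappa_j .
\]
By induction $\lambda_j$ is supported in $|w|\le r_j$, and
$\sum|\lambda_j|\le Cr_j^2$. Put $\Xi_0=0$ and
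\begin{gather*}
\Xi_j(x)=\sum_w\lambda_j(w)\,\bV_{j-1}(x+\gamma_w)\,\bB_{j-1}(x+w)\,\bV_{j-1}(x+\gamma_w)^{-1},\\
\hat\alpha_j=(1-\Xi_j)\alpha_j .
\end{gather*}
Both $\Xi_j(x)$ and $\Xi_{j-1}(x+z)$, for $|z|\le r$, are $O(\ve)$. Let $\hat a$
and $\hat{\mathsf v}$ be defined from $\hat\alpha_{j-1}$ as $a$ and $\mathsf v$
were from $\alpha_{j-1}$.

\begin{lemma}\label{lemcorr}
$|\hat\alpha_j(x)-\hat a(x)|\le C\ve\,(\omega+\ve|a|)$.
\end{lemma}

\begin{proof}
In good gauges the conjugations in $\Xi_j$ and $\Xi_{j-1}$ may be dropped, with
error $O(\ve^2)$. By \eqref{Bavg},
$\phi_{j-1}*\bB_{j-2}=\bB_{j-1}+O(\ve^2/r^2)$ if $j\ge2$. Therefore, modulo
$O(\ve^2)$,
\[
\phi_j*\Xi_{j-1}=\psi_j*\lambda_{j-1}*\phi_{j-1}*\bB_{j-2}
=\psi_j*\lambda_{j-1}*\bB_{j-1}=\Xi_j-\kappa_j*\bB_{j-1}.
\]
For $j=1$ the equality of the outer members is immediate. So by \eqref{one},
\[
\hat\alpha_j=a-(\phi_j*\Xi_{j-1})a+O(\ve\omega+\ve^2|a|).
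\]
The same formula holds for $\hat a$, because $\Ez_z|\alpha^z-a|\le\omega$.
\end{proof}

\begin{lemma}\label{lemosc}
Let $\L$ be a cube and $\L^+$ its $2r$-neighborhood. If $\ve$ is small on $\L$
then
\[
\sum_\L\omega^2\le C\sum_{\L^+}\mathsf v+C\sum_\L\ve^2|a|^2 .
\]
\end{lemma}

\begin{proof}
Fix $x\in\L$, use good gauges at $x$, and write $\ve=\ve_j(x)$. For
$|y-x|\le2r$,
\[
\Ez_z|\alpha(y+z)-a(y)|^2\le C\big(\mathsf v(y)+\ve^2|a(y)|^2\big).
\]
If $|y-y'|<r/2$, the averaging cubes around $y$ and $y'$ share at least an
eighth of their points. Hence
\[
|a(y)-a(y')|^2\le C\big(\mathsf v(y)+\mathsf v(y')+\ve^2|a(y)|^2+\ve^2|a(y')|^2\big).
\]
Let $|w|\le r$ and $|z|<r/2$. Join $x$ to $y=x+w-z$ by four such steps, through
points $x+u_0,\dots,x+u_4$, where the $u_l$ depend only on $w-z$. Replace each
$\ve|a(x+u_l)|$ by $\ve|a(x)|+\ve|a(x+u_l)-a(x)|$, and absorb the differences
on the left. Since $\alpha^w(x)=(1+O(\ve))\alpha^z(y)$, we obtain
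\[
|\alpha^w(x)-a(x)|^2\le C\Big(|\alpha^z(y)-a(y)|^2+\sum_l\mathsf v(x+u_l)+\ve^2|a(x)|^2\Big).
\]
Sum over $x\in\L$, average over $z$, and integrate with respect to $\nu(w)$.
\end{proof}

\subsection{The energy estimate}

\begin{proof}[Proof of Theorem \ref{thmS}]
Put $\L_k=\L(x,r_k)$, and let $\L_{j-1}$ be the $3r_j$-neighborhood of $\L_j$.
All these cubes lie in $\L(x,6r_k)$. Define
\[
u_0=0,\qquad u_j=\phi_j*u_{j-1}+\ve_j^2 .
\]
Then $u_j=\sum_{i\le j}\phi_j*\cdots*\phi_{i+1}*\ve_i^2$, and \eqref{carl} shows
that $u_j\le C\eta$ on $\L(x,6r_k)$. With a constant $C_1$ to be specified, let
\[
\Omega(u)=1+\frac1{1+4C_1u},\qquad
\mathcal E_j=\sum_{\L_j}\Omega(u_j)\,|\hat\alpha_j|^2 .
\]
We assert that $\mathcal E_j\le\mathcal E_{j-1}$. Put
$D=\sum_{\L_j^+}\hat{\mathsf v}$ and $F=\sum_{\L_j^+}\ve^2|\hat a|^2$. Because
$\Xi_{j-1}=O(\ve)$, we have
$\mathsf v+\ve^2|a|^2\le C(\hat{\mathsf v}+\ve^2|\hat a|^2)$. So Lemma
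\ref{lemosc} gives $\sum_{\L_j}(\omega+\ve|a|)^2\le C(D+F)$. By Lemma
\ref{lemcorr}, the Schwarz inequality and $1\le\Omega\le2$,
\begin{equation}\label{en1}
\mathcal E_j-\sum_{\L_j}\Omega(u_j)|\hat a|^2
\le C\sqrt{F(D+F)}+C\eta(D+F)\le D+C_1F
\end{equation}
for small $\eta$. This determines $C_1$, which does not depend on the choice
made in $\Omega$. Now take $\eta$ so small that $4C_1u_j\le1$. On this range
$\Omega'\le-C_1$. The function $(u,\alpha)\mapsto|\alpha|^2/(1+4C_1u)$ is
jointly convex. So Jensen's inequality gives, at each point,
\begin{align*}
\phi_j*\big(\Omega(u_{j-1})|\hat\alpha_{j-1}|^2\big)
&\ge\Omega(\phi_j*u_{j-1})|\hat a|^2+\hat{\mathsf v}\\
&\ge\Omega(u_j)|\hat a|^2+C_1\ve^2|\hat a|^2+\hat{\mathsf v}.
\end{align*}
Sum this over $\L_j^+$ and compare with \eqref{en1} to get the assertion.

The map $\pol$ is Lipschitz on the compact set of matrices within distance
$1/2$ of $U(N)$. Hence $\mathcal E_0\le Cd^2$, and consequently
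\begin{equation}\label{L2}
\sum_{\L_j}|\alpha_j|^2\le Cd^2,\qquad 0\le j\le k .
\end{equation}
By the Schwarz inequality $|a|\le Cr_j^{-3/2}d$ on $\L_j$. So \eqref{one} gives
\[
\max_{\L_j}|\alpha_j|\le Cr_j^{-3/2}d+C\sqrt\eta\,\max_{\L_{j-1}}|\alpha_{j-1}| .
\]
If $C\sqrt\eta\le\frac123^{-3/2}$, induction yields
$\max_{\L_k}|\alpha_k|\le Cr_k^{-3/2}d$.

Finally, $|g_j-g_{j-1}|\le Cr_j\,\nu*|\alpha_{j-1}|$. By \eqref{L2} the
$\ell^2(\L_k)$ norm of $g_k-1$ is at most $Cr_kd$. So some $y\in\L_k$ has
$|g_k(y)-1|\le Cr_k^{-1/2}d$. Join $x$ to $y$ by a path $\gamma$ in $\L_k$ of
length at most $3r_k$. The bound on $\alpha_k$ shows that $g_k(x)$ is within
$Cr_k^{-1/2}d$ of the unitary matrix $\bV_k(\gamma)1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corLip}]
Take two regular fields, at distance $d$ on the large cube. The function $g_k$
is periodic in $x_3$. Summing the bound on $\alpha_k$ along $\gamma_l$ gives
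\[
|V_k(\gamma_l)g_k(x)-g_k(x)V_k'(\gamma_l)|\le CDr_k^{-1/2}d .
\]
Replace $g_k(x)$ by the nearest unitary matrix. It follows that $X$ is
Lipschitz on the set of regular fields, with the stated constant $L$. Here we
used that the cube covers each link of $\Z^2\times\Z_n$ a bounded number of
times, since $r_k\le n$. Let $X^*(\tU)$ be the infimum of
$X(\tU')+L|\tU-\tU'|$ over regular $\tU'$, truncated at $\sup\Phi$. This is
gauge invariant, because gauge transformations are isometries which preserve
regularity.
\end{proof}

\section{Apriori estimates}\label{secAP}

In this section we show that fields are regular with overwhelming probability,
and prove Theorem \ref{thmA}. Choose $J$ so that among any $J$ unit vectors in
$\M$ there are two at distance at most $1/100$. Put $A=20J+200$, and
\[
p_k=\Pr\big(\tU\text{ is not $(k-1)$-regular on }\L(0,Ar_k)\big).
\]

\begin{proposition}\label{propreg}
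There is a constant $c_1>0$ such that, for large $\beta$ and
$K=\lfloor c_1\beta\rfloor$, we have $p_k\le e^{-c\beta}$ whenever $k\le K$ and
$r_k\le n$.
\end{proposition}

The proof depends on the following two lemmas.

\subsection{Bad rows}

Let $\zeta_0(x)$ be the largest of the numbers $|U(\partial p)-1|$ and
$|\xi(b)|$, over the plaquettes and links of the slice based at $x$. Put
$s_0=1$. Iterating \eqref{Bavg} gives, for $k<k_0$,
\begin{equation}\label{low}
\min(1,\delta_k(x))\le C_\vt\max_{\L(x,20r_k)}\zeta_0 .
\end{equation}
Let $k=0$ or $k\ge k_0$. A row $\mathcal R\subset s_k\Z^3$ of level $k$ and
length $m$ will be called \emph{bad} if
\[
\sum_{x\in\mathcal R}\zeta_k(x)^2>\eta_1(1+m/K).
\]

\begin{lemma}\label{lemdet}
Choose $\vt$ and $\eta$ small, and then $\eta_1$ small. If $\L(x,\rho+100r_k)$
contains no bad row of level at most $k$, then the field is $k$-regular on
$\L(x,\rho)$.
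\end{lemma}

\begin{proof}
For $k<k_0$ this follows from \eqref{low}. Indeed the $20r_k$-neighborhood of a
row of length $m$ is covered by $C_\vt$ rows of level $0$ and length at most
$C_\vt m$.

Let $k\ge k_0$. By induction the field is $(k-1)$-regular on
$\L(x,\rho+60r_k)$. Let $\mathcal R$ be a row of level $k$ and length $m$ in
$\L(x,\rho)$. By \eqref{cover} and \eqref{reg} we have $\ve_k^2\le C\eta$ on
$\mathcal R$, and $\sum_{\mathcal R}\ve_k^2\le C\eta(1+m/K)$. The points $y$
which occur in Lemma \ref{lemnet}, as the center runs over $\mathcal R$, form
at most $C\vt^{-3}$ rows of length $m$. None of these is bad. Hence
\[
\sum_{\mathcal R}\delta_k^2\le\big(C\vt^{-7}\eta_1+C(\vt^2+\eta)\eta\big)(1+m/K)
\le\eta(1+m/K).
\]
\end{proof}

We now fix $\vt,\eta,\eta_1$, depending only on $N$. We take $\vt$ and $\eta$
small enough also for the two further requirements that appear below.

\subsection{The curvature along a row}

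\begin{lemma}\label{lemrow}
Let $k=0$ or $k_0\le k\le K$, with $r_k\le n$. Let $\mathcal R$ be a row of
level $k$ and length $m$, with $mr_k\le3An$. Then for all $\lambda>0$
\begin{equation}\label{row}
\Pr\Big(\sum_{\mathcal R}\zeta_k^2>\lambda^2\Big)\le C^me^{-c\beta\lambda^2}+Cm\,p_k .
\end{equation}
For $k=0$ the last term may be omitted.
\end{lemma}

\begin{proof}
For $k=0$ use Corollary \ref{corplaq} for each of the three orientations of
plaquettes, and the Gaussian law of $\xi$. The row covers each point of the
time circle at most $3A$ times.

Let $k\ge k_0$ and $r=r_k$. Fix $i<j$. It suffices to prove \eqref{row} with
$|v_k^{ij}|$ in place of $\zeta_k$. Let $\mathcal G$ be the event that the
field is $(k-1)$-regular on $\L(x,Ar)$ for every $x\in\mathcal R$. Then
$\Pr(\mathcal G^c)\le mp_k$. For a family $X=(X_x)_{x\in\mathcal R}$ write
$\|X\|$ for its Euclidean norm.

\medskip\noindent\emph{Step 1. Gauge invariant quantities vary slowly.} For
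$x\in\mathcal R$ let $v_x(t)$ be $v_k^{ij}(x+te_i)$, transported to $x$ by
$V_k$ along the straight line. Put
\[
Z_x(t,t')=\big(|v_x(t)|+|v_x(t')|-10|v_x(t)-v_x(t')|\big)_+ .
\]
We will use these for $|t|,|t'|\le10Jr$ and $|t-t'|\le4Jr$. Both $|v_x(t)|$ and
$Z_x(t,t')$ are observables of the kind considered in Corollary \ref{corLip},
with base point $x+te_i$. Let $X_x$ be either of them. On $\mathcal G$ it agrees
with its extension $X_x^*$. The supports of the $X_x^*$ have bounded overlap, so
$\sum\mu_xX_x^*$ has Lipschitz constant at most $Cr^{-1/2}\|\mu\|$ for all real
$\mu_x$. Apply Theorem \ref{thmG} with $\rho=Cr$, and then \eqref{quad}. If
$\tau$ shifts the arguments $t,t'$ by a common amount within the above range,
we obtain
\begin{equation}\label{slow}
\Pr\big(\mathcal G,\ \|X-\tau X\|>\lambda\big)\le2^me^{-c\beta\lambda^2}.
\end{equation}

\medskip\noindent\emph{Step 2. Reduction to nearly parallel pairs.} Let
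$t_a=4ar$ for $0\le a<J$. Then
\begin{equation}\label{pigeon}
|v_x(0)|\le\sum_{a<b}Z_x(t_a,t_b)+100\sum_a\big||v_x(t_a)|-|v_x(0)|\big| .
\end{equation}
To see this we may assume that all the lengths $|v_x(t_a)|$ are within one
percent of $|v_x(0)|>0$. Two of the directions are then within $1/100$ of each
other. For that pair $|v_x(t_a)-v_x(t_b)|\le0.031|v_x(0)|$, so that
$Z_x(t_a,t_b)\ge|v_x(0)|$.

The second sum in \eqref{pigeon} is controlled by \eqref{slow}. It remains to
bound $\|Z(t_a,t_b)\|$ for each pair.

\medskip\noindent\emph{Step 3. Nearly parallel pairs are improbable.} Let
$t_*=(t_a+t_b)/2$ and $t=(t_b-t_a)/2\ge2r$. Let $\Theta$ be the reflection of
$x_i$ whose mirror contains the points $y=x+t_*e_i$, $x\in\mathcal R$. Put
\[
Z^0=Z(t_*-t,t_*+t),\quad Z^+=Z(t_*+t,t_*+3t),\quad Z^-=Z(t_*-3t,t_*-t).
\]
Then $Z^+$ depends only on one side of the mirror, and $Z^-=\Theta Z^+$ by
\eqref{odd}. Let $\hat v_\pm$ be the unit vectors in the directions of
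$v_k^{ij}(y\pm te_i)$, or zero if these vanish. With $\sigma_\bz$ from Lemma
\ref{lemmirror}, define
\[
w_x=\big(\sigma_\bz^{-1}\hat v_+\sigma_\bz\big)_\bz\in L^2(\text{routes};\M).
\]
This has norm at most $1$ and depends on the same side as $Z^+$. By
\eqref{odd} and Lemma \ref{lemmirror} we have, on $\mathcal G$,
\[
\<w_x,\Theta w_x\>=-\<\hat v_+,h\hat v_-h^{-1}\>+O(\sqrt\eta).
\]
If $Z_x^0>0$ then $|\hat v_+-h\hat v_-h^{-1}|\le0.4$, and the inner product on
the right is at least $0.92$. We require $\eta$ to be so small that
\begin{equation}\label{anti}
\<w_x,\Theta w_x\>\le-3/4\qquad\text{on }\mathcal G\cap\{Z^0_x>0\}.
\end{equation}

Let $W=(Z_x^+w_x)_{x\in\mathcal R}/\|Z^+\|$ if $\|Z^+\|>\lambda$, and $W=0$
otherwise. Then $\|W\|\le1$, and by \eqref{RP}
\begin{equation}\label{pos}
\E\<W,\Theta W\>\ge0 .
\end{equation}
Let $\mathcal H$ be the part of $\mathcal G$ on which
$\|Z^\pm-Z^0\|\le\lambda/100$ for both signs. On
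$\mathcal H\cap\{\|Z^0\|>2\lambda\}$, and more generally on the part
$\mathcal H'$ of $\mathcal H$ where both $\|Z^\pm\|>\lambda$, we have
\[
\sum_xZ^+_xZ^-_x\ge\|Z^+\|\|Z^-\|-2\cdot10^{-4}\lambda^2,\qquad
\sum_{Z^0_x=0}Z_x^+Z_x^-\le10^{-4}\lambda^2 .
\]
Together with \eqref{anti} this gives $\<W,\Theta W\>\le-1/2$ on $\mathcal H'$.
On the rest of $\mathcal H$ the inner product is zero. So \eqref{pos} implies
$\Pr(\mathcal H')\le2\Pr(\mathcal H^c)$. Hence, by \eqref{slow},
\[
\Pr(\|Z^0\|>2\lambda)\le3\Pr(\mathcal H^c)\le6\cdot2^me^{-c\beta\lambda^2}+3mp_k .
\]
\end{proof}

\subsection{Induction over scales}

\begin{proof}[Proof of Proposition \ref{propreg}]
Let $q_k$ be the supremum of $\Pr(\mathcal R\text{ is bad})/m$ over the rows
$\mathcal R\subset s_k\Z^3$ of level $k$ with $mr_k\le3An$. Put $q_k=0$ for
$0<k<k_0$. Take $\lambda^2=\eta_1(1+m/K)$ in \eqref{row}. If $K/\beta$ is small
then $e^{-c\beta\eta_1m/K}$ compensates the factor $C^m$. Thus
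\[
q_0\le Ce^{-c\beta},\qquad q_k\le Ce^{-c\beta}+Cp_k .
\]
Clearly $p_0\le Ce^{-c\beta}$. For $k\ge1$ apply Lemma \ref{lemdet} at level
$k-1$. In the cube $\L(0,Ar_k+100r_{k-1})$, a row of level $j$ in $s_j\Z^3$ has
at most $C3^{3(k-j)}$ possible starting points. Its length is at most
$C3^{k-j}$, and satisfies $mr_j\le3An$. Hence
\[
p_k\le C\sum_{j<k}3^{5(k-j)}q_j .
\]
So $\tilde q_k=3^{-5k}q_k$ satisfies
$\tilde q_k\le Ce^{-c\beta}+C\sum_{j<k}\tilde q_j$. It follows that
$p_k\le C^{k+1}e^{-c\beta}$, with constants independent of $K$. This is at most
$e^{-c\beta/2}$ for $k\le c_1\beta$, if $c_1$ is small and $\beta$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The hypothesis ensures that $\beta$ is large and $k\le K$. For $p\ge1$ let
$D_k=\|\min(1,\delta_k(x))\|_p$, which does not depend on $x$. Lemma
\ref{lemrow} with $m=1$, and Proposition \ref{propreg}, give
$\Pr(\zeta_k>\lambda)\le Ce^{-c\beta\lambda^2}$ for $\lambda\le1$. Hence
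$\|\min(1,\zeta_k)\|_p\le C\sqrt{p/\beta}$. By \eqref{low},
$D_k\le C\sqrt{p/\beta}$ for $k<k_0$.

For $k\ge k_0$ use Lemma \ref{lemnet} and \eqref{cover} on the event that the
field is $(k-1)$-regular on $\L(x,Ar_k)$. The complement contributes at most
$e^{-c\beta/p}\le C\sqrt{p/\beta}$. We find
\[
D_k\le C\sqrt{p/\beta}+C'(\vt+\sqrt\eta)\max(D_{k-1},D_{k-2}),
\]
where $C'$ is independent of $\vt$ and $\eta$. Our last requirement on these
constants is that $C'(\vt+\sqrt\eta)\le1/2$. Then $D_k\le C\sqrt{p/\beta}$ for
all $k$ in the stated range and all $p$. This is equivalent to the theorem.
\end{proof}

\section{Long range order}\label{secLRO}

Here we complete the proofs of Theorems \ref{thmO} and \ref{thmD}. Let $k$ be
as in Theorem \ref{thmO} and put $r=r_k$, so that $8r\le n<24r$. If $C_0$ is
large then $\beta$ is large and $(k+1)/\beta$ is as small as we please. In
particular Theorem \ref{thmA} and Proposition \ref{propreg} apply. We orient the
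time circle downwards. The opposite choice replaces $\Pi$ and $P_x$ by their
complex conjugates.

\subsection{The smoothed Polyakov loop}

Call the vertical links between times $1$ and $0$ the \emph{first layer}. Write
$b_y$ for the downward link of this layer at the spatial position $y$.

\begin{lemma}\label{lemQ}
If $C_0$ is large then $\|\Pi\|_2\ge9/10$. Moreover there is a finite sum
\begin{equation}\label{Q}
Q=\sum_y\tr\big(V_0(b_y)\,c_y\big)
\end{equation}
with $\|\Pi-Q\|_2\le1/10$, in which the $c_y$ are bounded local functions that
do not depend on any link of the first layer.
\end{lemma}

\begin{proof}
Let $\Theta$ be the time reflection, whose mirrors are $x_3=0$ and $x_3=n/2$.
Cut the time circle at the times $\pm2r$. Each of the two arcs is symmetric
about one mirror and has half-length at least $2r$. Apply Lemma
\ref{lemmirror} to both arcs, with independent routes. This gives a matrix
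$\sigma$ leading from time $2r$ down to time $0$, and a matrix $\tilde\sigma$
leading from time $2r$ up to time $n/2$. They depend on the times in $[0,3r]$
and $[r,n/2]$ respectively. Put $u=\tilde\sigma^{-1}\sigma$ and
\[
\Pi_\bz=\tr\big(\sigma(\Theta\sigma)^{-1}(\Theta\tilde\sigma)\tilde\sigma^{-1}\big)
=\tr\big(u\,(\Theta u)^*\big),
\]
where $\bz$ now stands for the pair of routes. By \eqref{mirror}, \eqref{cover}
and Theorem \ref{thmA},
\begin{equation}\label{Pi}
\Ez_\bz\|\Pi-\Pi_\bz\|_2^2\le Ck/\beta\le1/100 .
\end{equation}

The representation $u\mapsto u\otimes\bar u$ of $U(N)$ is the sum of the
trivial representation and another unitary representation $\pi$. Therefore
\[
|\Pi_\bz|^2=1+\sum_{l,l'}\pi(u)_{ll'}\,\overline{\Theta\pi(u)_{ll'}} .
\]
Since $u$ depends only on the times in $[0,n/2]$, \eqref{RP} gives
$\|\Pi_\bz\|_2\ge1$. (For the unsmoothed loop this observation is due to Borgs
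and Seiler \cite{BS}.) With \eqref{Pi} we get $\|\Pi\|_2\ge9/10$. Finally put
$Q=\Ez_\bz\Pi_\bz$. It has the form \eqref{Q} by Lemma \ref{lemmirror}a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmO}]
Apply Corollary \ref{corLip} to the real and imaginary parts of $\Pi$. This
gives a function $\Pi^*$ with Lipschitz constant $Cr^{-1/2}$, and
$\|\Pi-\Pi^*\|_2\le Ce^{-c\beta}$ by Proposition \ref{propreg}. The function
$\mathcal M_\rho\Pi^*$ is an average of $(\rho/r)^2$ translates whose supports
have bounded overlap. Its Lipschitz constant is therefore at most
$Cr^{-1/2}(r/\rho)$, and its support has width at most $C\rho$. Also
$\mathcal M_{2\rho}\Pi^*$ is the mean of four translates of
$\mathcal M_\rho\Pi^*$. So Theorem \ref{thmG}, expanded to second order, gives
\[
\|\mathcal M_{2\rho}\Pi^*-\mathcal M_\rho\Pi^*\|_2\le C\Big(\frac r{\beta\rho}\Big)^{1/2}.
\]
This is summable over $\rho=2^jr$. Hence
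$\|\mathcal M_\rho\Pi-\Pi\|_2\le C\beta^{-1/2}$ for all $\rho$, and Lemma
\ref{lemQ} finishes the proof.
\end{proof}

\subsection{The unsmoothed Polyakov loop}

We deduce Theorem \ref{thmD} from Theorem \ref{thmO} by means of the following
comparison.

\begin{lemma}\label{lemmono}
Let $X$ be the product of one matrix entry of $U(b_y)$ with finitely many
matrix entries, or their conjugates, of links outside the first layer. If
$\tau_x$ is the translation by $x\in\Z^3$, then $\mathcal C(x)\ge0$ and
\[
|\E[X\,\overline{\tau_xX}]|\le\mathcal C(x)^{1/n}.
\]
\end{lemma}

\begin{proof}
It suffices to prove this on a torus. Let $\mathcal T$ be the transfer operator
in the time direction. Its kernel is the integral, over the vertical links of
one layer, of the weight of that layer. Let $\mathcal T_x$ be the operator on
$\mathbb C^N\otimes\mathbb C^N$ valued functions whose kernel has the
additional factor $U(b_y)\otimes\overline{U(b_{y+x})}$. Both operators are
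self-adjoint. Since $n$ is even, their Schatten norms satisfy
\[
\|\mathcal T\|_n^n=\Tr\mathcal T^n,\qquad
\|\mathcal T_x\|_n^n=\Tr\mathcal T_x^n=\mathcal C(x)\Tr\mathcal T^n .
\]
Now $\E[X\overline{\tau_xX}]\Tr\mathcal T^n$ is the trace of a product of $n$
operators, one for each layer. Assign the factors from the spatial links at
times $0$ and $1$ to the neighboring layers. The operator for the first layer
is then a matrix entry of $\mathcal T_x$, and has norm at most
$\|\mathcal T_x\|_n$. Every other operator has a kernel dominated pointwise by
that of $\mathcal T$. Its norm is at most $\|\mathcal T\|_n$, again because $n$
is even. Apply H\"older's inequality for Schatten norms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
By Theorem \ref{thmO} and Lemma \ref{lemQ}, $\|\mathcal M_\rho Q\|_2\ge0.65$ for
all $\rho$. Let $q=\E[Q\mid U]$. Distant translates of $Q$ are independent given
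$U$, so $\|\mathcal M_\rho(Q-q)\|_2\to0$ as $\rho\to\infty$. By the unitary
invariance of the noise, $\E[V_0(b)\mid U]$ is a constant multiple of $U(b)$.
Hence
\[
q=\sum_y\tr\big(U(b_y)\,c_y'\big),
\]
where the $c'_y$ are bounded local functions of the links outside the first
layer. Approximate them in $L^2$ by polynomials in the matrix entries of these
links and their conjugates. We obtain a finite linear combination $q'$ of
functions $X$ as in Lemma \ref{lemmono}, with $\|q-q'\|_2\le1/10$. Then
$\liminf\|\mathcal M_\rho q'\|_2\ge1/2$. So $\|\mathcal M_\rho X\|_2$ does not
tend to zero for at least one of these $X$. By Lemma \ref{lemmono},
\begin{equation}\label{limsup}
\limsup_{|x|\to\infty}\mathcal C(x)>0 .
\end{equation}

Next use the positive transfer operator $T\mathsf P$ in the direction $e_1$,
with eigenvalues $t_l\ge0$. On the torus, for $0\le R\le M$,
\[
\mathcal C(Re_1)=\mathrm{const}\sum_{l,l'}t_l^{M-R}\,t_{l'}^{R}\,|(P_0)_{ll'}|^2 .
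\]
This is convex in $R$ and symmetric about $M/2$, so it is non-increasing for
$R\le M/2$. The Schwarz inequality in the corresponding sum for $\mathcal C(x)$
gives $\mathcal C(x)\le\mathcal C(|x_1|e_1)$. By symmetry among the spatial
axes, $\mathcal C(x)\le\mathcal C(|x|e_1)$. These inequalities pass to the
periodic state, and with \eqref{limsup} they prove \eqref{LRO}.

Finally, by the ergodic theorem the Ces\`aro means of $P_{Re_1}$ converge
almost surely and in $L^2$. Their limit $P_\infty$ is tail measurable, and
$\E|P_\infty|^2=\lim_R\mathcal C(Re_1)>0$. Decompose the periodic state into
extremal Gibbs states \cite{Ge}. In almost every component $P_\infty$ is a
constant, and in some of them this constant is not zero. The center symmetry
multiplies $P_\infty$ by $\zeta\ne1$, so it cannot preserve such a component.
\end{proof}

\end{document}
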